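\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\backslash}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\fin}{\mathrm{fin}}

\title[Lifting from $GL_6$ to the exceptional domain]{Lifting from $GL_6$ to holomorphic cusp forms on the exceptional domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

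\begin{document}
\begin{abstract}
Let $\mathfrak T\subset\C^{27}$ be the tube domain of type $E_{7,3}$ and $\Gamma$ Baily's modular group. Kim and Yamauchi lifted elliptic eigenforms to holomorphic cusp forms for $\Gamma$. We show that their lift is the most degenerate case of a lift from $GL_6$. Every regular algebraic representation of $GL_6$ of symplectic type, whose weights are at least $8$ apart, gives a non-zero holomorphic Hecke eigen cusp form on $\mathfrak T$. The level is arbitrary, and level one goes to level one. In particular, any three elliptic eigenforms of level one and weights $k$, $k-8$, $k-16$ lift to a cusp form of weight $k$ for $\Gamma$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\bG$ be Baily's simply connected $\Q$-group of type $E_{7,3}$, acting on the tube domain $\mathfrak T\subset\C^{27}$, and put $\Gamma=\bG(\Z)$ \cite{B}. Following Ikeda \cite{Ik}, Kim and Yamauchi \cite{KY1} attached to each eigenform $f\in S_{k-8}(SL_2(\Z))$ a non-zero Hecke eigen cusp form of weight $k$ for $\Gamma$. With the method of Ikeda and Yamana \cite{IY}, they later lifted newforms of higher level without supercuspidal components \cite{KY2}. In both papers the input is one form on $GL_2$, and the lift is an explicit Fourier series. Our aim is to replace $GL_2$ by $GL_6$.

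We start from distinct cuspidal representations $\pi_1,\dots,\pi_r$ of $PGL_{n_1}(\A),\dots,PGL_{n_r}(\A)$, where $\A$ is the adele ring of $\Q$. They are to be of symplectic type, that is, $L(s,\pi_i,\wedge^2)$ has a pole at $s=1$. So $n_i$ is even, and the condition is empty if $n_i=2$. For positive integers $d_i$ with $\sum n_id_i=6$, put
\begin{equation}\label{Pi}
\Pi=\mathop{\boxplus}_{i=1}^r\ \mathop{\boxplus}_{j=1}^{d_i}\ \pi_i|\det|^{2(d_i+1-2j)}.
\end{equation}
The main case is the one where all $d_i=1$. We assume that $\Pi_\infty$ has infinitesimal character $\{\pm\frac{w_1}2,\pm\frac{w_2}2,\pm\frac{w_3}2\}$, with odd positive integers satisfying
\begin{equation}\label{gap}
w_1\ge w_2+8,\qquad w_2\ge w_3+8.
\end{equation}
For $w_1>w_2>w_3$, this says exactly that the corresponding infinitesimal character of $E_7$ is regular. Put
$$a=\tfrac12(w_1-w_2-8),\qquad b=\tfrac12(w_2-w_3-8),\qquad k=w_3+17.$$
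Cusp forms on $\mathfrak T$ of weight $(a,b;k)$ are recalled in Section \ref{real}. For $a=b=0$ they are the scalar valued forms of weight $k$.

Let $G$ be the adjoint group of $\bG$. Its dual group $\widehat G$ is the simply connected $E_7(\C)$, and it contains the dual pair $G_2\times Sp_6$. If $\Pi_p$ is unramified, with Satake parameter $c_p(\Pi)\in Sp_6(\C)$, put
$$c_p=\mathrm{pr}\begin{pmatrix}p^{1/2}&\\&p^{-1/2}\end{pmatrix}\cdot c_p(\Pi)\in\widehat G,$$
where $\mathrm{pr}:SL_2\to G_2$ is the principal homomorphism.

\begin{theorem}\label{main}
For every $\Pi$ as in \eqref{Pi} and \eqref{gap} there is a non-zero holomorphic cusp form $F$ on $\mathfrak T$ of weight $(a,b;k)$, for a congruence subgroup, with the following property. It belongs to a cuspidal representation $\pi_F$ of $G(\A)$ which is unramified, with Satake parameter $c_p$, at every prime $p$ where $\Pi$ is unramified. If $\Pi$ has level one, then $F$ can be taken to be a Hecke eigenform with respect to $\Gamma$.
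\end{theorem}

There is no condition on root numbers or on ramified components. For $f\in S_{k-8}(SL_2(\Z))$ and
\begin{equation}\label{KY}
\Pi=\pi_f|\det|^4\boxplus\pi_f\boxplus\pi_f|\det|^{-4},
\end{equation}
we get a cusp form with the weight, level and Hecke eigenvalues of the lift in \cite{KY1}. At the other extreme, $\Pi$ may be cuspidal. For example, the representation $\Delta_{23,15,7}$ of Chenevier and Renard \cite{CR} gives a scalar valued cusp form of weight $24$ for $\Gamma$.

Let $\wedge^3_0$ be the $14$-dimensional constituent of the third exterior power of $Sp_6$.

\begin{theorem}\label{L}
Away from the ramified primes, the degree $56$ $L$-function of $\pi_F$ is
$$L(s,\pi_F,St)=L(s,\Pi,\wedge^3_0)\prod_{j=-3}^3L(s+j,\Pi).$$
\end{theorem}

\begin{corollary}\label{triple}
Let $f_1,f_2,f_3$ be normalized cuspidal eigenforms for $SL_2(\Z)$ of weights $k$, $k-8$, $k-16$. There is a Hecke eigen cusp form of weight $k$ for $\Gamma$ whose degree $56$ $L$-function is
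$$L(s,\pi_{f_1}\times\pi_{f_2}\times\pi_{f_3})\prod_{i=1}^3\Big(L(s,\pi_{f_i})\prod_{j=-3}^3L(s+j,\pi_{f_i})\Big).$$
The forms attached to the different triples are linearly independent.
\end{corollary}

This case alone gives about $(k/12)^3$ lifts of weight $k$, against about $k/12$ in \cite{KY1}. Our method has limits. It gives no formula for the Fourier coefficients, and we prove neither multiplicity one nor a converse (see Remark \ref{converse}). We also do not treat the weights $k<18$ or the non-trivial central characters which \cite{KY2} allows in the case \eqref{KY}.

The proof first constructs the lift on the split group of type $E_7$, as a residue of an Eisenstein series. It then moves the lift to $G$ by the stable trace formula \cite{A2,MW2}. The last cases of the weighted fundamental lemma, on which that formula rests, are proved in a recent preprint of Halleck-Dub\'e \cite{HD}. Cohomological representations have been moved between inner forms in this way for classical groups, for instance in \cite{Ta,RW}. There the spectrum of the quasi-split group is known. For $E_7$ it is not, and unknown cusp forms with the same Hecke eigenvalues might cancel the residue in the trace formula. We show that such a cancellation would force a generic discrete series to occur with these eigenvalues. We exclude this by applying the method of Burger and Sarnak \cite{BS} to a Jacobi group.

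Sections \ref{dual} and \ref{real} fix notation for the dual group and the real forms. Section \ref{eis} constructs the residue. Section \ref{jacobi} excludes the generic discrete series, and Section \ref{endo} limits the endoscopic terms. In Section \ref{compare} we derive linear relations between multiplicities, and in Section \ref{construction} we deduce Theorem \ref{main} from them. Section \ref{Lfun} computes the $L$-function. Two lemmas on enveloping algebras are proved in the Appendix.

\section{The dual group of type $E_7$}\label{dual}
Let $G^*$ be the split adjoint $\Q$-group of type $E_7$ and $\bG^*$ its simply connected cover. Let $\Phi$ be the root system and $W$ the Weyl group. We number the simple roots $\alpha_i$ and the fundamental weights $\varpi_i$ as Bourbaki does: $1,3,4,5,6,7$ is a chain, and $2$ is joined to $4$. Roots and coroots are identified by the form with $(\alpha,\alpha)=2$. The weight lattice $\mathcal P$ is then the cocharacter lattice of $G^*$, and the root lattice $\mathcal Q$ is that of a maximal torus $\widehat T\subset\widehat G$. A set of nodes $I$ determines a root system $\Phi_I$, a Weyl group $W_I$, a half-sum of positive roots $\rho_I$ and a Levi subgroup $\widehat L_I$. Put
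$$D=\{2,3,4,5\},\qquad E=\{1,2,3,4,5,6\}.$$
The positive roots orthogonal to $\Phi_D$, with their coefficients on $\alpha_1,\dots,\alpha_7$, are
\begin{equation}\label{beta}
\beta_1=\varpi_1=2234321,\quad \beta_2=\varpi_6-\varpi_1=0112221,\quad \beta_3=2\varpi_7-\varpi_6=\alpha_7.
\end{equation}
The group $G_2$ lies in $\widehat L_D$ and contains a principal $SL_2$ of it. Its centralizer $Sp_6$ has the maximal torus $\{\prod\beta_i(x_i)\}$, with eigenvalues $x_i^{\pm1}$ in the standard representation. The roots outside $\Phi_D$ take the values $x_i^{\pm2}$ and $x_i^{\pm1}x_j^{\pm1}$ $(i\ne j)$ on this torus. The group
$$\mathcal S=\langle\beta_1(-1),\beta_2(-1),\beta_3(-1)\rangle$$
contains the centre $\{\pm1\}$ of $\widehat G$, since $\beta_1+\beta_2+\beta_3=2\varpi_7$.

From now on $\Pi$ is fixed. Since $\rho_D=3\alpha_2+3\alpha_3+5\alpha_4+3\alpha_5$, we have
$$\Lambda:=\rho_D+\tfrac12\sum w_i\beta_i=\lambda+\rho,\qquad \lambda=a\varpi_1+b\varpi_6+(k-18)\varpi_7,$$
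where $\rho$ is the half-sum of the positive roots of $\Phi$. So $\Lambda$ is regular, dominant and integral. Each $\pi_i$ is regular algebraic and self-dual, hence tempered at every place \cite{Ca}.

If all $d_i=1$, put $I_0=D$. If some $d_i=2$, then by \eqref{gap} the twists of $\pi_i$ account either for $w_1,w_2$ or for $w_2,w_3$; put $I_0=D\cup\{1\}$ or $D\cup\{6\}$ accordingly. If $d_1=3$, put $I_0=E$. In these four cases $\rho_{I_0}-\rho_D$ is
$$0,\qquad 2\beta_1-2\beta_2,\qquad 2\beta_2-2\beta_3,\qquad 4\beta_1-4\beta_3.$$
Therefore $\lambda$ is orthogonal to $\Phi_{I_0}$, and up to conjugacy
\begin{equation}\label{cp}
c_p=u_p\,p^{\rho_{I_0}},\qquad u_p=\prod\beta_i(x_i),\quad |x_i|=1.
\end{equation}
Here $u_p$ is the Satake parameter of $\boxplus_i\pi_i^{\boxplus d_i}$, and it is central in $\widehat L_{I_0}$.

Call an odd prime $p$ \emph{good} if $\Pi_p$ is unramified and $\alpha(u_p)^2\ne1$ for all roots $\alpha\notin\Phi_{I_0}$.

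\begin{lemma}\label{good}
Infinitely many good primes split completely in any given number field.
\end{lemma}
\begin{proof}
It is enough that the Satake eigenvalues of $\pi_1\boxplus\dots\boxplus\pi_r$ have distinct squares. Take the sum of the $\ell$-adic Galois representations of the $\pi_i$ \cite{CH}, Tate twisted to have the same weight. Its Hodge--Tate weights are distinct. By \cite{Sen}, the Hodge--Tate cocharacter lies in the identity component of the Zariski closure of the image. So the discriminant of the characteristic polynomial of $g^2$ does not vanish identically on that component, nor on the image of any open subgroup. Now apply Chebotarev's theorem.
\end{proof}

\section{Real forms and modular forms on the exceptional domain}\label{real}
Fix a compact real form of $G^*_\C$ with maximal torus $T$. For $t\in\mathcal P/2\mathcal P$, let $G_t$ be its twist by $t(-1)\in T$. Let $\bG_t$ be the simply connected cover of $G_t$, and $\theta$ the Cartan involution. A root $\alpha$ is non-compact if and only if $(t,\alpha)$ is odd. We identify $t$ with its set of non-compact nodes. Then $t^*=\{1,\dots,7\}$ gives $G^*_\R$, and $t^h=\{7\}$ gives $G_\R$. In general $G_t$ is one of these two groups exactly when $t-t^*\in\mathcal Q$, that is, when $t\cap\{2,5,7\}$ has odd cardinality.

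Let $\cT$ be the set of $t$ for which $\beta_1,\beta_2,\beta_3$ are all non-compact. By \eqref{beta},
$$\cT=\{t:\ 7\in t,\ \text{and $t$ contains all or none of $2,3,5$}\}.$$
It contains $t^*$ and $t^h$, and $t-t^*\in\mathcal Q$ for all $t\in\cT$.

For a set of nodes $I$, let $I^t$ be the union of the connected components of $I$ which meet $t$. We say that $I$ is \emph{$t$-reduced} if $I^t=I$. The number $q_t(I)$ of non-compact positive roots in $\Phi_I$ satisfies
\begin{equation}\label{parity}
q_t(I)\equiv(t,2\rho_I)\pmod 2.
\end{equation}
If $\lambda\perp\Phi_I$, the standard parabolic subalgebra $\mathfrak q_I$ defines a representation $A_t(I)=A_{\mathfrak q_I}(\lambda)$ of $\bG_t(\R)$. It depends only on $I^t$. We need three facts.

\begin{enumerate}
\item[(R1)] Every irreducible unitary representation with infinitesimal character $\Lambda$ is $A_{\mathfrak q}(\lambda)$ for a $\theta$-stable $\mathfrak q$ whose Levi subgroup has no compact simple factor \cite{SR}. This $\mathfrak q$ is unique up to the maximal compact subgroup $K$. So the representation can be written as $A_t(I)$, for some $t$ and some $t$-reduced $I$.
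\item[(R2)] The Langlands parameter of $A_t(I)$ restricts on $\C^\times$ to $z^\Lambda\bar z^{-\Lambda+2\rho_I-2\rho_{I'}}$, where $I'\subset I$ is the set of black nodes in the Satake diagram of the Levi subgroup \cite[Theorem 6.16]{VZ}.
\item[(R3)] Let $Y_{\mathfrak q}$ be the set of $K_\C$-conjugates of Borel subalgebras contained in $\mathfrak q$. In the Grothendieck group,
$$A_{\mathfrak q}(\lambda)=\sum_{x\subset Y_{\mathfrak q}}(-1)^{\dim Y_{\mathfrak q}-\dim x}X(x).$$
Here $x$ runs over $K_\C$-orbits, and $X(x)$ is the standard module attached to $x$ and $\Lambda$. This is Zuckerman's formula \cite[Section 8]{AJ}.
\end{enumerate}

The representation $A_{t^*}(\emptyset)$ is a generic discrete series. The representation $A_{t^h}(\emptyset)$ is the holomorphic discrete series of $\bG(\R)$ with lowest $K$-type
$$\lambda+18\varpi_7=a\varpi_1+b\varpi_6+k\varpi_7.$$
This $K$-type defines a factor of automorphy on $\mathfrak T$, which we call the weight $(a,b;k)$. The holomorphic cusp forms of this weight for an arithmetic group $\Gamma'$ correspond to the homomorphisms $A_{t^h}(\emptyset)\to L^2_{\rm cusp}(\Gamma'\ba\bG(\R))$. For $a=b=0$ the factor is $j(g,Z)^k$, in the notation of \cite{KY1}.

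\section{Residues of Eisenstein series on the split group}\label{eis}
Embed $\mathcal H=\prod Sp_{n_i}(\C)$ in $Sp_6(\C)$, repeating the $i$-th factor $d_i$ times, so that $\widehat L_{I_0}$ is the centralizer of its maximal torus. Let $\mathcal C\supset G_2$ be its connected centralizer in $\widehat G$. The five dual pairs which occur, and their standard branching rules, are as follows. Representations are denoted by their dimensions.
$$
\begin{array}{c|c|c|c|c}
(n_i,d_i)&\mathcal H&\mathcal C&I_0&\operatorname{Lie}\widehat G/\operatorname{Lie}(\mathcal H\times\mathcal C)\\ \hline
(6,1)&Sp_6&G_2&D_4&14\otimes7\\
(4,1),(2,1)&Sp_4\times SL_2&Spin_7&D_4&5\otimes7+(4\otimes2)\otimes8\\
(2,1),(2,1),(2,1)&SL_2^3&Spin_8&D_4&\sum_{i<j}(2_i\otimes2_j)\otimes8_{ij}\\
(2,2),(2,1)&SL_2^2&Spin_9&D_5&3\otimes9+(2\otimes2)\otimes16\\
(2,3)&SL_2&F_4&E_6&3\otimes26
\end{array}
$$
In each case the principal $SL_2$ of $\mathcal C$ is principal in $\widehat L_{I_0}$. The next proposition follows the pattern of Jacquet's construction for $GL_n$ \cite{Ja}.

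\begin{prop}\label{residue}
The discrete spectrum of $G^*$ contains a representation $\pi^*_\infty\otimes\pi_\fin$ with the following properties.
\begin{enumerate}
\item If $\Pi_p$ is unramified, then the component at $p$ is unramified with parameter $c_p$.
\item The pull-back of $\pi^*_\infty$ to $\bG^*(\R)$ contains $A_t(I_0)$ for some $t\in\cT$ with $t\supset I_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widehat A$ be a maximal torus of $\mathcal C$. Its centralizer $\widehat M$ has connected centre $\widehat A$ and derived group $\prod SL_{n_i}^{d_i}$. So the Levi subgroup $M\subset G^*$ dual to it maps onto $\prod PGL_{n_i}^{d_i}$, with a split torus as kernel. Let $\sigma$ be the pull-back of $\bigotimes\pi_i^{\otimes d_i}$ to $M(\A)$. Let $\nu_0\in\operatorname{Lie}\widehat A$ be the half-sum of the positive coroots of $\mathcal C$. It is conjugate to $\rho_{I_0}$ in $\widehat L_{I_0}$. Hence $\sigma\otimes\nu_0$ has Satake parameters $c_p$ in $\widehat G$, and its archimedean parameter restricts on $\C^\times$ to a conjugate of
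\begin{equation}\label{param}
z^\Lambda\bar z^{-\Lambda+2\rho_{I_0}}.
\end{equation}

Let $\xi$ be a non-zero weight of $\widehat A$ on $\operatorname{Lie}\widehat G$. By the table, $2\xi$ is not a weight and $\xi(\nu_0)\in\Z$. The table also gives the $L$-function $L_\xi(s)$ of $\sigma$ attached to the weight space. If $\xi$ is a root of $\mathcal C$, it is $\zeta(s)$, $L(s,\pi_i,\wedge^2)$ or $L(s,\pi_i\times\pi_i)$, and it has a simple pole at $s=1$. Otherwise it is $L(s,\pi_i\times\pi_j)$ with $i\ne j$, which is holomorphic and non-zero at $s=1$.

Choose a parabolic subgroup with Levi factor $M$ whose closed chamber contains $\nu_0$, and form the Eisenstein series $\mathcal E(\varphi,\nu)$ from $\sigma$. The operators $M(w,\nu)$ in its constant terms are products of rank one operators, one for each $\xi>0$ with $w\xi<0$. If $\xi(\nu_0)=0$, the rank one operator is holomorphic and unitary at $\nu_0$. If $\xi(\nu_0)\ge1$, it is the ratio of partial $L$-functions $L_\xi(\xi(\nu))/L_\xi(1+\xi(\nu))$ times finitely many local integrals. These converge near $\nu_0$, because $\sigma$ is tempered. So a pole through $\nu_0$ occurs exactly when $\xi$ is a simple root of $\mathcal C$. By \cite[IV.1.9]{MW1},
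$$\mathcal R(\varphi)=\lim_{\nu\to\nu_0}\ \prod_{\xi\text{ simple in }\mathcal C}(\xi(\nu)-1)\cdot\mathcal E(\varphi,\nu)$$
exists. Its constant terms involve only those $w$ which make every simple root of $\mathcal C$ negative. The simple coroots of $\mathcal C$ form a basis of $\operatorname{Lie}\widehat A$, and $\nu_0$ has positive coefficients in this basis. So each such $w\nu_0$ lies in the open cone spanned by the negative roots, and $\mathcal R(\varphi)$ is square integrable \cite[I.4.11]{MW1}.

The terms for different $w$ have different infinitesimal characters on the Levi subgroups, since $\Lambda$ is regular. So they do not cancel. For the longest $w$, apply first the factors with $\xi(\nu_0)=0$; their product is an isomorphism. Up to a non-zero constant, the residue of the remaining product is at each place the long intertwining operator of the Langlands classification. Hence the discrete spectrum contains a tensor product of Langlands quotients of $\Ind(\sigma_v\otimes\nu_0)$, and we may take it spherical wherever $\sigma_p$ is. This gives (1).

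By (R1), the pull-back of $\pi^*_\infty$ contains some $A_t(I)$ with $I$ $t$-reduced. By (R2) and \eqref{param}, $\rho_I-\rho_{I'}=\rho_{I_0}$. The left side involves every simple root in $I$, because $I'$ contains no component of $I$. So $I=I_0$ and $I'=\emptyset$. The Levi subgroup is thus quasi-split, and after conjugating by $W_{I_0}$ we have $t\supset I_0$. Since $G_t$ is split and $2,5\in t$, we also have $7\in t$.
\end{proof}

\section{The Jacobi group and generic discrete series}\label{jacobi}
This section proves the following vanishing theorem.

\begin{theorem}\label{generic}
Let $\pi$ be a representation in the discrete spectrum of $G^*$ which is unramified with parameter $c_p$ at a good prime $p$. Then the pull-back of $\pi_\infty$ does not contain $A_{t^*}(\emptyset)$.
\end{theorem}

Suppose that it does. Then $\pi$ is cuspidal \cite{Wa}. By restriction we get a cuspidal representation $\pi'$ of $\bG^*(\A)$ such that $\pi'_\infty$ is a generic discrete series.

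Let $I$ be the one among $D$, $D\cup\{6\}$, $E$ which is $W$-conjugate to $I_0$. Let $\bar P_I\subset\bG^*$ be the opposite standard parabolic subgroup. By \eqref{cp}, $\pi'_p$ is a constituent of $\Ind_{\bar P_I}^{\bG^*}\chi$ for a unitary unramified character $\chi$. As $p$ is good, only $W_{I_0}$ fixes $u_p$ modulo the centre. By the geometric lemma the induced representation has only scalar endomorphisms. Being unitary, it is irreducible, and so it equals $\pi'_p$.

\subsection{The Jacobi group and its Weil representation}
Let $\bJ=\bL\ltimes\bV$ be the derived group of the Heisenberg parabolic subgroup of $\bG^*$. Here $\bL=Spin_{12}$ belongs to the nodes $2,\dots,7$. The centre $\mathbf Z$ of $\bV$ is the root group of $\beta_1$, and $\bV/\mathbf Z$ is a half-spin representation of dimension $32$. A root $SL_2$ of $\bL$ acts on it by eight copies of the standard representation and a trivial representation. As eight is even, the metaplectic cover splits over $\bL$, locally and globally. The splittings are unique, since the groups are perfect. So each non-trivial character $\psi$ of $\mathbf Z$ gives a Weil representation $\omega_\psi$ of $\bJ$.

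Over a local field, the irreducible unitary representations of $\bJ$ on which $\mathbf Z$ acts by $\psi$ are the $\omega_\psi\otimes\tau$, with $\tau$ in the unitary dual of $\bL$. In the Fell topology,
\begin{equation}\label{fell}
\omega_{\psi_n}\otimes\tau_n\to\omega_\psi\otimes\tau\quad\text{implies}\quad\tau_n\to\tau.
\end{equation}
Indeed $\psi_n\to\psi$. After conjugating by elements $\beta_1(y_n)$ with $y_n\to1$, which centralize $\bL$, we may assume $\psi_n=\psi$. For fixed $\psi$, Mackey's bijection is a homeomorphism. For a unitary representation $\sigma$ of $\bL$, the Plancherel formula of $\bV$ gives
\begin{equation}\label{planch}
\Ind_\bL^\bJ\sigma=\int^\oplus\omega_\psi\otimes(\sigma\otimes\bar\omega_\psi|_\bL)\,d\psi.
\end{equation}

We use coordinates in which the roots of $\bL$ are $\pm\epsilon_i\pm\epsilon_j$. If the parameter of a spherical representation has real part $(\nu_1,\dots,\nu_6)$, we call the numbers $\pm\nu_i$ its \emph{exponents}.

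\begin{lemma}\label{padic}
The restriction of $\pi'_p$ to $\bJ(\Q_p)$ weakly contains some $\omega_\psi\otimes\tau_p$, where $\tau_p$ is spherical and has an exponent $\ge\frac12$.
\end{lemma}
\begin{proof}
Since $\bar P_I\bJ$ is open with complement of measure zero, the restriction is unitarily induced from the character $\chi$ of $\bJ\cap\bar P_I$. We look at the unramified $\psi$, which form an open set.

If $I=E$, then $\bJ\cap\bar P_I$ is the product of a parabolic subgroup $R\subset\bL$ of type $A_5$ and a Lagrangian subgroup of $\bV$. The $\psi$-component is $\omega_\psi\otimes\Ind_R^\bL\chi'$, with $\chi'$ unitary and unramified. Its spherical constituent has the exponent $\frac52$.

Otherwise $\bJ\cap\bar P_I\subset\bL$, and \eqref{planch} applies with $\sigma=\Ind_{\bL\cap\bar P_I}^\bL\chi$. The parameter of $\sigma$ is regular, and its real part is $\nu=(3,2,1,0,0,0)$ or $(4,3,2,1,0,0)$. Let $\phi_\sigma$ and $\phi_\omega$ be the spherical matrix coefficients of $\sigma$ and $\bar\omega_\psi$. Then $\phi_\sigma\phi_\omega=\int\phi_\tau\,d\mu(\tau)$ for a probability measure $\mu$ on the spherical unitary dual. Its support is compact and is weakly contained in $\sigma\otimes\bar\omega_\psi$. Let $\kappa$ be the largest exponent on this support.

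Evaluate at $y(p)$, where $y=n(\epsilon_1+\epsilon_2)+y'$, the cocharacter $y'$ is fixed and dominant, and $n\to\infty$. The usual bound for spherical functions gives, for every $\varepsilon>0$,
$$p^{(\rho_\bL,y)}|\phi_\sigma\phi_\omega(y(p))|\ll p^{(2\kappa+\varepsilon)n}.$$
On $\epsilon_1+\epsilon_2$, eight half-spin weights take the value $1$, eight the value $-1$, and sixteen the value $0$. Hence $|\phi_\omega(y(p))|\asymp p^{-4n}$. By Macdonald's formula \cite{Mac}, $p^{(\rho_\bL,y)}\phi_\sigma(y(p))$ is a linear combination of distinct characters of $y$, and a character of modulus $p^{(\nu,y)}$ has non-zero coefficient. By independence of characters we can choose $y'$ so that the combination is $\gg p^{5n}$ for infinitely many $n$. Therefore $5-4\le2\kappa$.
\end{proof}

\subsection{Restriction to the Jacobi group}
\begin{lemma}\label{BS}
Let $\tau_p$ be as in Lemma \ref{padic}. If $\omega_\psi\otimes\tau_\infty$ is weakly contained in $\pi'_\infty|_{\bJ(\R)}$, then $\tau_\infty$ is tempered, and $\tau_\infty\otimes\tau_p$ is weakly contained in $L^2(\bL(\Q)\ba\bL(\A))$.
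\end{lemma}
\begin{proof}
The restriction of a discrete series lies in a multiple of the regular representation. So temperedness follows from \eqref{fell} and from \eqref{planch} with $\sigma=L^2(\bL(\R))$.

For the second claim we follow \cite{BS}. Let $\varphi\in\pi'$ be a cusp form fixed by $K_\ell=\bG^*(\Z_\ell)$, where $\ell\ne p$. Let $h\in\bJ(\R)\times\bJ(\Q_p)$, and give all quotients volume one. By the equidistribution of Hecke points \cite{COU} and dominated convergence, $\langle\pi'(h)\varphi,\varphi\rangle$ is the limit of the averages of
$$\int_{\bJ(\Q)\ba\bJ(\A)}\varphi(xhg)\overline{\varphi(xg)}\,dx$$
over $g$ in a sequence of double cosets of $K_\ell$ tending to infinity. So the restriction of $\pi'_\infty\otimes\pi'_p$ is weakly contained in $L^2(\bJ(\Q)\ba\bJ(\A))$. This space is the sum of a part where $\mathbf Z$ acts trivially and of the spaces $\omega_{\psi'}\otimes L^2(\bL(\Q)\ba\bL(\A))$, for the non-trivial characters $\psi'$ of $\Q\ba\A$. Now use \eqref{fell}.
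\end{proof}

\begin{lemma}\label{wall}
Let $\tau_\infty$ be as in Lemma \ref{BS}, with infinitesimal character $(x_1,\dots,x_6)$. Then two of the twelve numbers $\pm x_i$ differ by a real number in $[\frac1{145},12]$.
\end{lemma}
\begin{proof}
The conclusion is a closed condition. Being spherical is an open condition, and parameters and infinitesimal characters vary continuously. So we may replace $\tau_\infty\otimes\tau_p$ by the components of a unitary automorphic representation $\tau$ of $\bL(\A)$, where $\tau_p$ is spherical with an exponent $\ge\frac12-\frac1{290}$. By unitarity, all exponents are at most $5$.

Extend the cuspidal support of $\tau$ to the corresponding Levi subgroup of $GSpin_{12}$ \cite[Chapter 4]{HS}. After a twist by a Hecke character, the extension is unramified at $p$, and the central subgroup $\R_{>0}$ of $GSpin_{12}(\R)$ acts trivially. We use the theorem of Cai, Friedberg and Kaplan \cite[Theorem 0.1 and Section 2]{CFK}: a cuspidal representation of split $GSpin_{2m}$ has an automorphic transfer to $GL_{2m}$, which can be chosen to be the local transfer at $\infty$ and at a given unramified prime. Taking cuspidal supports, we get unitary cuspidal representations $\varrho_j$ of general linear groups, unramified at $p$, and real numbers $s_j$ with the following property. The $\varrho_j|\det|^{s_j}$ together have the exponents of $\tau_p$ and the infinitesimal character $X=\{\pm x_i\}$.

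The exponents of $\varrho_{j,p}$ are at most $\frac12-\frac1{145}$ in absolute value \cite{LRS}. So some $s_j$ lies in $[\frac1{290},6]$. Let $x$ be an entry of the infinitesimal character of $\varrho_j|\det|^{s_j}$. Then $2s_j-\bar x\in X$, because $\varrho_{j,\infty}$ is unitary. Also $-\bar x\in X$, because $\tau_\infty$ is unitary. These two numbers differ by $2s_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For tempered $\tau_\infty$ the real parts of the $x_i$ lie in $\frac14\Z$. Write $X_1,\dots,X_{12}$ for the $\pm x_i$. The non-zero invariant polynomial
$$\prod_{i\ne j}\prod_{m=1}^{48}\big(X_i-X_j-\tfrac m4\big)$$
defines a central element $z$ of $U(\mathfrak l)$. By Lemma \ref{wall}, $z$ kills every $\tau_\infty$ of Lemma \ref{BS}.

Let $\tilde z\in U(\mathfrak j)$ be the element attached to $z$ in Section \ref{verma}. It acts on $\omega_\psi\otimes\tau_\infty$ by a multiple of $\tau_\infty(z)$, and it acts by zero when $\mathbf Z$ acts trivially. Decomposing $\pi'_\infty|_{\bJ(\R)}$ as a direct integral, we see that $\tilde z$ annihilates $\pi'_\infty$. The annihilator of a generic discrete series is a minimal primitive ideal \cite[Theorem 6.2]{V}, hence the annihilator of a Verma module. This contradicts Lemma \ref{vermalemma}.
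\end{proof}

\section{Endoscopic contributions}\label{endo}
Let $t\in\cT$. Then $G_t$ is the twist of $G_{t^*}=G^*_\R$ by the cocycle $(t-t^*)(-1)$, and this cocycle lifts to the simply connected group. Recall that $H^1(\Q,\bG^*)=H^1(\R,\bG^*)$ and $H^1(\Q_p,\bG^*)=1$. So $G_t$ extends to a pure inner twist of $G^*$ over $\Q$ which is trivial at all finite places. By the Hasse principle this $\Q$-group is $G^*$ or $G$.

Fix $\pi_\fin$ as in Proposition \ref{residue}. Let $m(\cdot)$ denote multiplicity in the discrete spectrum of $G_t$, and put
$$\Theta_t=\sum_{\pi_\infty}m(\pi_\infty\otimes\pi_\fin)\,\Theta_{\pi_\infty},$$
where $\pi_\infty$ runs over the irreducible representations with infinitesimal character $\Lambda$.

Since $\widehat G$ is simply connected, centralizers of semisimple elements are connected. So every elliptic endoscopic group $H$ of $G^*$ is split, with $\widehat H$ the centralizer of some $s\in\widehat T$. The proper ones have type $D_6A_1$, $A_7$, $A_5A_2$ or $A_3A_3A_1$. We use the transfer factors $\Delta_t$ attached to the pure inner twist and to a global Whittaker datum. Their product over all places is the canonical adelic factor \cite[Proposition 4.4.1]{Kal}. At the finite places they do not depend on $t$.

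The stabilization \cite{A2,MW2,HD} states that
$$I^{G_t}_{\rm disc}(f)=\sum_H\iota(H)\,S^H_{\rm disc}(f^H),$$
where the $S^H_{\rm disc}$ are stable and the constants $\iota(H)$ do not depend on $t$. The identity can be separated according to the infinitesimal character and the unramified Hecke eigenvalues \cite[Section 3.3]{A3}. For a regular infinitesimal character, $I_{\rm disc}$ is the trace on the discrete spectrum \cite[Section 3]{A1}. Only finitely many representations of given level and infinitesimal character occur. So one test function at the ramified primes isolates $\pi_\fin$ for all $t$. We obtain
\begin{equation}\label{stab}
\Theta_t=\sum_H\operatorname{Tran}_H^{G_t}(\Theta^H),
\end{equation}
where each $\Theta^H$ is a stable virtual character of $H(\R)$ which does not depend on $t$.

The proper $H$ need not drop out of \eqref{stab}. The following restriction on them will be enough.

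\begin{prop}\label{position}
Let $\Lambda_H\in\operatorname{Lie}\widehat T$ represent an infinitesimal character occurring in $\Theta^H$. Conjugate the pair $(s,\Lambda_H)$ by $W$ so that $\Lambda_H=\Lambda$. Then $s\in\mathcal S$.
\end{prop}
\begin{proof}
We may assume that $H$ is proper. By definition, $S^H_{\rm disc}$ is $I^H_{\rm disc}$ minus the stable terms of the proper elliptic endoscopic groups of $H$. Iterate this, using $z$-extensions and unitary auxiliary data where they are needed. We reach a quasi-split group $H_1$ and a unitary representation $\tau$ in its discrete spectrum, whose infinitesimal character transfers to $\Lambda_H$ and whose Satake parameters transfer to $c_p$ for almost all $p$. The root system $\Phi_1$ of $\widehat H_1$ is a subsystem of that of $\widehat H$.

By Lemma \ref{good}, choose such a $p$ which is good and at which $H_1$ is split. Up to a unitary central factor, the parameter of $\tau_p$ is $w(u_pp^{\rho_{I_0}})$ for some $w\in W$. The roots in $\Phi_1$ which are trivial on $wu_p$ form the system $\Phi'=\Phi_1\cap w\Phi_{I_0}$. Let $\rho'$ be the half-sum of the roots in $\Phi'\cap w\Phi^+_{I_0}$. By the reduction to real infinitesimal character \cite{BM}, the unitarity of $\tau_p$ implies that $w\rho_{I_0}$ is a unitary spherical parameter for $\Phi'$. Its spherical function is then bounded, so $w\rho_{I_0}$ lies in the convex hull of the Weyl conjugates of $\rho'$ \cite{Mac}. Thus $\|\rho_{I_0}\|\le\|\rho'\|$. On the other hand $(w\rho_{I_0},\alpha)\ge1=(\rho',\alpha)$ for each simple root $\alpha$ of $\Phi'$, so $(w\rho_{I_0},\rho')\ge\|\rho'\|^2$. Together these give $\|w\rho_{I_0}-\rho'\|^2\le0$. Hence $\Phi'=w\Phi_{I_0}$.

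In particular $\Phi_1\supset w\Phi_D$. So $H$ has type $D_6A_1$, and $H_1$ has exactly one simple factor of type $D_n$ with $4\le n\le6$. If $n=6$, this is the factor of $H$, and it is split. Let $H'$ be the simply connected cover of this factor. The parameter of $\tau_p$ takes the value $p$ on the simple roots of $w\Phi_D$. So the pull-back of $\tau_p$ to $H'(\Q_p)$ is a subquotient of a representation induced from a character of a parabolic subgroup of type $D_4$. Apply Lemma \ref{pfaff} to the restrictions to $H'(\A)$ of the forms in $\tau$. It shows that their infinitesimal character has the entries $3,2,1,0$.

Consequently $\widehat H$ has four roots which form a diagram of type $D_4$ and take the value $1$ on $\Lambda$. Since $\Lambda$ is regular, dominant and integral, these roots are simple. So they are $\alpha_2,\dots,\alpha_5$. Finally $s=\pm\beta(-1)$, where $\beta$ is a root of the factor $A_1$ of $\widehat H$. This root is orthogonal to $\Phi_D$, so it is one of the $\pm\beta_i$.
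\end{proof}

\section{Relations between multiplicities}\label{compare}
For $t\in\cT$ and $t$-reduced $I$, let $m_t(I)\ge0$ be the multiplicity of $A_t(I)$ in the pull-back of $\Theta_t$ to $\bG_t(\R)$. We put $m_t(I)=0$ if $\lambda$ is not orthogonal to $\Phi_I$. For $t$-reduced $J$, put
$$e_t(J)=\sum_{I\supset J,\ I^t=I}(-1)^{q_t(I)}m_t(I).$$
The following relations are modelled on the stable characters of Adams and Johnson \cite{AJ}.

\begin{prop}\label{relation}
Let $t\in\cT$ and let $J$ be $t$-reduced. Assume that $t$ meets $D$, or that $J\subset\{7\}$. Then $e_t(J)=e_{t^*}(J)$.
\end{prop}
\begin{proof}
We will read off $e_t(J)$ from $\Theta_t$ on a suitable Cartan subgroup.

\emph{Step 1: the Cartan subgroup.} For a connected component $C$ of $J$, let $\gamma_C$ be the sum of its simple roots. Attach to $C$ the root $\gamma_C$, unless $C$ contains both $1$ and $6$. In that case attach the two orthogonal roots $\alpha_1+\alpha_3$ and $\gamma_C-\alpha_1$. Let $\Sigma$ be the set of all these roots. They are mutually orthogonal, they form part of a basis of $\mathcal Q$, and $\Sigma\subset\Phi_I$ if and only if $J\subset I$.

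We claim that some $W_J$-conjugate of $t$ lies in $\cT$ and makes every root of $\Sigma$ non-compact. Each $\Phi_C$ has a non-compact root, and $W_C$ is transitive on roots. If $1,6\in C$, then $C$ has type $A_5$, $A_6$, $E_6$ or $E_7$, and $W_C$ is transitive on ordered pairs of orthogonal roots. In this case $t$ meets $D$, so one of the pairs $(\alpha_3,\alpha_5)$, $(\alpha_4,\alpha_3+\alpha_4+\alpha_5)$ is non-compact. Hence some $wt$ with $w\in W_J$ makes $\Sigma$ non-compact. The difference $wt-t$ is represented by an element of $\Z\Phi_J$. By \eqref{beta}, $wt\in\cT$ if the coefficients of $\alpha_1$ and $\alpha_6$ in this element are even. The reflection in $\gamma\in\Sigma$ adds $\gamma$ to $wt$ and keeps $\Sigma$ non-compact. By the choice of $\Sigma$, such reflections can make both coefficients even. This proves the claim.

Conjugation by $W_J$ does not change $e_t(J)$, and the claim applies to $t^*$ too. So it suffices to prove $e_t(J)=e_{t'}(J)$ when $t,t'\in\cT$ both make $\Sigma$ non-compact. Represent $t'-t$ by an element $\mu\in\mathcal P$ orthogonal to $\Sigma$. The Cayley transform $\mathbf c$ through $\Sigma$ commutes with $\mu(-1)$. So $T'=\mathbf cT\mathbf c^{-1}$ is a maximal torus of both $G_t$ and $G_{t'}$, with the same real structure. Transport roots and weights to $T'$ by $\mathbf c$. The real roots are $\pm\Sigma$.

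Fix a component $\Omega$ of the regular set of $\operatorname{Lie}T'(\R)$ on which the roots in $\Sigma$ are positive. Let $d$ be the Weyl discriminant. For a virtual character $\Theta$ with infinitesimal character $\Lambda$ and for small $Y\in\Omega$, the function $(|d|^{1/2}\Theta)(\exp Y)$ is a linear combination of the $e^{w\Lambda(Y)}$. Let $\cf(\Theta)$ be the coefficient of $e^{\Lambda(Y)}$.

\emph{Step 2: $\cf(\Theta_t)=\cf(\Theta_{t'})$.} By the Weyl integration formula, for strongly regular $\delta\in T'(\R)$,
$$\big(|d|^{1/2}\operatorname{Tran}_H^{G_t}\Theta^H\big)(\delta)=\sum_{\delta_H}\Delta_t(\delta_H,\delta)\,\big(|d_H|^{1/2}\Theta^H\big)(\delta_H).$$
The sum is over stable classes in $H(\R)$, and $\Delta_t$ is taken without its discriminant term. The factor $\Delta_t$ is locally constant, since the embedding ${}^LH\subset{}^LG$ is trivial on the Weil group. Each $\delta_H$ comes with an isomorphism of its centralizer onto $T'$, which places $s$ in $\widehat T$. The group $G_{t'}$ is the twist of $G_t$ by $\mu(-1)\in T'$. So the transformation rule for transfer factors and Tate--Nakayama duality give
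$$\Delta_{t'}(\delta_H,\delta)=\mu(s)^{\pm1}\Delta_t(\delta_H,\delta).$$
A term contributes to $e^{\Lambda(Y)}$ only if the same isomorphism carries an infinitesimal character of $\Theta^H$ to $\Lambda$. Then $s\in\mathcal S$ by Proposition \ref{position}. All $(\mu,\beta_i)$ are even, because $t,t'\in\cT$. So $\mu(s)=1$, and Step 2 follows from \eqref{stab}.

\emph{Step 3: $\cf(\Theta_t)=\varepsilon\,e_t(J)$, with the same $\varepsilon\ne0$ for $t$ and $t'$.} Let $\mathfrak b$ be the standard Borel subalgebra and $x_0$ the $K_\C$-orbit of $\mathbf c\mathfrak b$. Each $X(x)$ is induced from a discrete series of a Levi subgroup $M_x$. We apply the formula for induced characters. If $T'$ is not conjugate into $M_x$, then $\cf(X(x))=0$. Suppose that it is conjugate to a torus which is not elliptic in $M_x$. In each term of the formula, some $\gamma\in\Sigma$ is then a real root of $M_x$. The exponents of a discrete series character on $\Omega$ pair non-positively with $\gamma$, while $(\Lambda,\gamma)>0$. So again $\cf(X(x))=0$. If $T'$ is the Cartan subgroup of $x$, the exponents form one orbit of the real Weyl group, and this orbit contains $\Lambda$ only for $x=x_0$.

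For $x=x_0$ the coefficient is $(-1)^{q(M_{x_0})}$ times a non-zero constant depending only on $T'$ and $\Omega$. Here $q$ is half the dimension of the symmetric space of the derived group. The sign is the same for $t$ and $t'$. Indeed the two Levi subgroups are inner forms of each other, and they have the Kottwitz signs of $G_t$ and $G_{t'}$ \cite{Ko}. These agree, since $q(G^*_\R)=35$ and $q(G_\R)=27$.

By (R3), $A_{\mathfrak q}(\lambda)$ therefore contributes to $\cf(\Theta_t)$ only if a conjugate of $\mathfrak q$ under $K_\C$ contains $\mathbf c\mathfrak b$. The parabolic subalgebra of type $I$ containing $\mathbf c\mathfrak b$ is $\theta$-stable if and only if $\Sigma\subset\Phi_I$, and then it is $\mathfrak q_I$. Moreover $\dim Y_{\mathfrak q_I}-\dim x_0$ is $q_t(I)$ minus an integer depending only on $\Sigma$. With (R1), this proves Step 3 and the proposition.
\end{proof}

Every set of nodes is $t^*$-reduced. Put $n(I)=(-1)^{q_{t^*}(I)}m_{t^*}(I)$.

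\begin{corollary}
If $t\in\cT$ meets $D$ and $J$ is $t$-reduced, then
\begin{equation}\label{mob}
(-1)^{q_t(J)}m_t(J)=\sum_{I:\ I^t=J}n(I).
\end{equation}
The multiplicity of the holomorphic discrete series is
\begin{equation}\label{hol}
m_{t^h}(\emptyset)=\sum_{I\subset E}n(I).
\end{equation}
\end{corollary}
\begin{proof}
For $t$-reduced $J$, we have $I\supset J$ if and only if $I^t\supset J$. So if we sum the two sides of \eqref{mob} over the $t$-reduced sets containing $J$, we get $e_t(J)$ and $e_{t^*}(J)$. Descending induction on $J$ gives \eqref{mob}. Every non-empty $t^h$-reduced set contains $7$. Hence $m_{t^h}(\emptyset)=e_{t^h}(\emptyset)-e_{t^h}(\{7\})$, and Proposition \ref{relation} gives \eqref{hol}.
\end{proof}

\section{Construction of the holomorphic lift}\label{construction}
The sum \eqref{hol} may have terms of both signs. We regroup it into non-negative terms.

\begin{lemma}\label{small}
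If $I\subset\{1,4,6\}$, then $n(I)=0$.
\end{lemma}
\begin{proof}
For $I=\emptyset$ this is Theorem \ref{generic}. Otherwise write $I=J\sqcup\{j\}$, and let $t\in\cT$ be the complement of $\{j\}$. The nodes $1,4,6$ are pairwise non-adjacent. So the sets on the right of \eqref{mob} are $J$ and $I$, and that relation reads
$$m_t(J)+m_{t^*}(I)=m_{t^*}(J).$$
The right side is zero by induction, and both terms on the left are non-negative.
\end{proof}

\begin{prop}\label{positive}
We have $m_{t^h}(\emptyset)\ge n(I_0)\ge1$.
\end{prop}
\begin{proof}
Let $t\in\cT$ meet $D$. Every node of $E$ outside $I_0$ is adjacent to $I_0$, and $7\in t$. So $I^t=I_0$ only for $I=I_0$. Also $q_t(I_0)$ is even by \eqref{parity}, because $\rho_{I_0}\in\mathcal Q$. Hence $m_t(I_0)=n(I_0)$ by \eqref{mob}. Proposition \ref{residue} now gives $n(I_0)\ge1$.

Take $t=\{4,7\}\in\cT$. By \eqref{hol} and \eqref{mob},
\begin{equation}\label{regroup}
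m_{t^h}(\emptyset)=\sum_J(-1)^{q_t(J)}m_t(J),
\end{equation}
where $J$ is empty or is a connected subset of $E$ containing $4$. By \eqref{parity}, $q_t(J)$ has the parity of the coefficient of $\alpha_4$ in $2\rho_J$. This coefficient is even for the types $D_4$, $D_5$, $E_6$. It is $j(m+1-j)$ if $4$ is the $j$-th node of a diagram of type $A_m$. So the sign in \eqref{regroup} is negative only for
$$J=\{4\},\qquad\{1,3,4\},\qquad\{1,3,4,5,6\},\qquad\{4,5,6\}.$$

If $I^t=\{4\}$, then $I\subset\{1,4,6\}$. So $m_t(\{4\})=0$ by \eqref{mob} and Lemma \ref{small}. In the second and third cases put $t'=\{1,4,7\}$, and in the fourth put $t'=\{4,6,7\}$. Then $t'\in\cT$, and $q_{t'}(J)$ is even by \eqref{parity}. Each of the conditions $I^t=J$ and $I^{t'}=J$ says that $J$ is a component of $I$ and $7\notin I$. So \eqref{mob} gives $-m_t(J)=m_{t'}(J)$, and both numbers vanish.

Thus no term of \eqref{regroup} is negative, and the term $J=I_0$ equals $n(I_0)$.
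\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{positive}, the discrete spectrum of $G$ contains a representation $\pi_F=\pi_\infty\otimes\pi_\fin$ such that the pull-back of $\pi_\infty$ contains $A_{t^h}(\emptyset)$. It is cuspidal, since $\pi_\infty$ is tempered \cite{Wa}. It has the required Satake parameters by Proposition \ref{residue}.

Baily's group is reductive over $\Z$ \cite{Gr}. Let $K_\fin=\prod_pG(\Z_p)$. The centre of the Siegel Levi subgroup of $G$ is a split torus of rank one. Its adelic points and the image of $\bG(\A)$ generate $G(\A)$. Strong approximation for $\bG$ then gives
\begin{equation}\label{approx}
G(\A)=G(\Q)G(\R)^\circ K_\fin.
\end{equation}
So the restriction of $A_{t^h}(\emptyset)\otimes v$ to $\bG(\R)$ is non-zero for some $v\in\pi_\fin$. This is a holomorphic cusp form $F$ of weight $(a,b;k)$ for a congruence subgroup. If $\Pi$ has level one, let $v$ be the $K_\fin$-fixed vector. Then $F$ is modular for $\Gamma$, it is non-zero by \eqref{approx}, and it is an eigenform of all Hecke operators.
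\end{proof}

\section{The standard $L$-function of the lift}\label{Lfun}
\begin{proof}[Proof of Theorem \ref{L}]
The $56$-dimensional representation restricts to $G_2\times Sp_6$ as $7\otimes6+1\otimes\wedge^3_0$. The principal $SL_2$ of $G_2$ acts irreducibly on the $7$-dimensional representation. So the eigenvalues of $c_p$ are those of $p^jc_p(\Pi)$ for $-3\le j\le3$, together with those of $\wedge^3_0c_p(\Pi)$.
\end{proof}

The weights of $\wedge^3_0$ are $x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}$ and the $x_i^{\pm1}$. In the case \eqref{KY} we have $(x_1,x_2,x_3)=(\alpha p^4,\alpha,\alpha p^{-4})$, where $\alpha^{\pm1}$ are the Satake parameters of $f$. The $L$-function becomes
$$L(s,{\rm Sym}^3\pi_f)\prod_{j=-4}^4L(s+j,\pi_f)\prod_{j=-8}^8L(s+j,\pi_f),$$
in agreement with \cite[Theorem 1.2]{KY1}.

\begin{proof}[Proof of Corollary \ref{triple}]
Take $\Pi=\pi_{f_1}\boxplus\pi_{f_2}\boxplus\pi_{f_3}$. Then $(w_1,w_2,w_3)=(k-1,k-9,k-17)$, so $a=b=0$. The formula follows from Theorem \ref{L} and the weights of $\wedge^3_0$. The eigenvalues of $c_p$ of modulus $p^3$ determine $c_p(\Pi)$. By strong multiplicity one, different triples give different representations $\pi_F$. By \eqref{approx}, the resulting forms on $\mathfrak T$ are linearly independent.
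\end{proof}

\begin{remark}\label{converse}
Arthur's conjectures attach to a holomorphic eigenform in the discrete series a homomorphism $SL_2\to\widehat G$ which is principal in some $\widehat L_I$ with $I\subset E$. Either all components of $I$ have type $A$, or $I$ has type $D_4$, $D_5$ or $E_6$. In the last three cases the centralizer of the $SL_2$ is $Sp_6$, $SL_2^2$ or $SL_2$, and the predicted parameters are the ones in \eqref{Pi}. So we expect that Theorem \ref{main} gives every system of Hecke eigenvalues of these three types, and that in level one each occurs once. Neither statement is proved here.
\end{remark}

\section{Appendix}
\subsection{Automorphic forms of low rank on spin groups}
The first half of the next proof is Howe's rank argument \cite{Ho}.

\begin{lemma}\label{pfaff}
Let $H'$ be a quasi-split simply connected $\Q$-group of type $D_n$, with $4\le n\le6$. Assume that it is split over $\Q_p$, and split over $\Q$ if $n=6$. Let $\mathcal V\ne0$ be a space of automorphic forms on $H'(\A)$, stable under $\mathfrak h'$ and $H'(\A_\fin)$, which has an infinitesimal character. Assume that, as a representation of $H'(\Q_p)$, it is a sum of subquotients of $\Ind_R\chi$, where $\chi$ is a character of a parabolic subgroup $R$ of type $D_4$. Then the infinitesimal character has, up to sign, the entries $3,2,1,0$.
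\end{lemma}
\begin{proof}
If $n=4$, then $H'(\Q_p)$ acts trivially, and $\mathcal V$ consists of constants by strong approximation.

Let $n=5$ or $6$. Write $H'=Spin(V)$ and $m=n-3$. The space $V$ has a rational isotropic subspace $U$ of dimension $2m$. For $n=6$ there are two families of these, and we use both. Let $N_U\simeq\wedge^2U$ be the corresponding abelian unipotent subgroup. Its characters are given by alternating forms $B$ on $U$.

Any conjugate of $R$ is the stabilizer of a full flag in an isotropic subspace $Y$ of dimension $m-1$. It contains $\wedge^2(U\cap Y^\perp)$, and $\dim(U\cap Y^\perp)>m$. A non-degenerate $B$ is non-zero on this subspace. By \cite[Theorem 6.9]{BZ}, the twisted Jacquet module of $\Ind_R\chi$ for such a $B$ vanishes. So the forms in $\mathcal V$ have no non-degenerate Fourier coefficients along $N_U$. The Pfaffian $\operatorname{Pf}_U\in U(\mathfrak n_U)$ therefore satisfies $(\operatorname{Pf}_U\varphi)(1)=0$ for all $\varphi\in\mathcal V$. It commutes with $H'(\A_\fin)$, and $H'(\Q)H'(\A_\fin)$ is dense. Hence $\operatorname{Pf}_U$ annihilates $\mathcal V$.

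Consider the equivariant map $\wedge^{2m}V_\C\to{\rm Sym}^m(\wedge^2V_\C)\to U(\mathfrak h')$. It sends the line $\wedge^{2m}U$ to $\C\operatorname{Pf}_U$, and these lines generate $\wedge^{2m}V_\C$. So the whole image annihilates $\mathcal V$. By Duflo's theorem \cite{Du}, it also annihilates an irreducible highest weight module with the same infinitesimal character. Let $(\mu_1,\dots,\mu_n)$ be the highest weight. For $i_1<\dots<i_m$, the image contains the central Pfaffian of the subalgebra $\mathfrak{so}_{2m}$ on these coordinates. Its eigenvalue on the highest weight vector gives
\begin{equation}\label{pf}
\prod_{l=1}^m(\mu_{i_l}+m-l)=0.
\end{equation}
Go through $i=1,\dots,n$ in order. Call $i$ exceptional if $\mu_i\ne l+1-m$, where $l$ is the number of exceptional indices before $i$. By \eqref{pf} at most $m-1$ indices are exceptional, so at least four are not. The $j$-th non-exceptional index is $i=j+l$, and the corresponding entry of the infinitesimal character is $\mu_i+n-i=4-j$.
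\end{proof}

\subsection{The Jacobi algebra acting on Verma modules}\label{verma}
Let $\mathfrak j=\mathfrak l\ltimes\mathfrak v$ be the complex Lie algebra of $\bJ$, and let $Z$ span the centre of $\mathfrak v$. For $Y\in\mathfrak l$, let $Q_Y\in U(\mathfrak v)$ be the symmetrized quadratic element with $[Q_Y,v]=Z[Y,v]$ for all $v\in\mathfrak v$. In the Weil representation, $Y$ acts as $Z^{-1}Q_Y$. The map $\eta(Y)=Y-Z^{-1}Q_Y$ extends to a homomorphism $U(\mathfrak l)\to U(\mathfrak j)[Z^{-1}]$, and $\eta(Y)$ acts on $\omega_\psi\otimes\tau$ as $1\otimes\tau(Y)$. For a central element $z\in U(\mathfrak l)$, put
$$\tilde z=Z^{1+\deg z}\eta(z)\in Z\cdot U(\mathfrak j).$$

\begin{lemma}\label{vermalemma}
If $z\ne0$, then $\tilde z$ does not annihilate any Verma module of $E_7$.
\end{lemma}
\begin{proof}
Annihilators are stable under conjugation, so we may use the opposite Borel subalgebra. As a $\mathfrak j$-module, the Verma module is then $U(\mathfrak j)\otimes_{U(\mathfrak l)}M=U(\mathfrak v)\otimes M$, where $M$ is a lowest weight Verma module of $\mathfrak l$. Modulo $Z-1$ we have
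$$\eta(Y)(u\otimes x)=-uQ_Y\otimes x+u\otimes Yx.$$
Use a generic dominant element to divide the half-spin weights into positive and negative ones. This gives Lagrangians $\mathfrak v^+$ and $\mathfrak v^-$. Divide $U(\mathfrak v)$ by the right ideal generated by $Z-1$ and $\mathfrak v^-$. The quotient $\omega'$ is an $\mathfrak l$-module under $u\mapsto-uQ_Y$. Its weights are bounded below, and they form a translate of the semigroup generated by the weights of $\mathfrak v^+$. This is a Zariski dense set.

If $\tilde z$ annihilated the Verma module, then $z$ would annihilate $\omega'\otimes M$. This module has an ascending filtration by Verma modules, whose lowest weights are the lowest weight of $M$ plus the weights of $\omega'$. So the Harish-Chandra image of $z$ would vanish on a Zariski dense set, and $z$ would be zero.
\end{proof}

\end{document}
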